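\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\1}{\mathbf1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\title[Hereditary approximation and quotients]{The hereditary approximation property does not pass to quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We exhibit a superreflexive Lorentz sequence space all of whose closed subspaces have the metric approximation property, although one of its quotients fails the approximation property (AP). Hence the hereditary approximation property passes neither to quotients nor to duals, and it implies neither the AP for pairs nor Lidskii's trace formula. This answers questions of Johnson and Szankowski. We also find the exact threshold in the Zygmund scale. In the Orlicz sequence space given by $t^2|\log t|^{2\alpha}$, all subspaces of all quotients have the AP if and only if $|\alpha|\le1$, and the same condition characterizes the AP for all pairs.
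\end{abstract}
\maketitle

\section{Introduction}
Banach spaces may be real or complex, and subspaces are always closed. A space $X$ has the approximation property (AP) when its identity is a limit of finite-rank operators, uniformly on compact sets. It has the metric approximation property (MAP) when contractions suffice. For reflexive spaces the two properties agree, by Grothendieck's Theorem \cite{G}. Following Figiel, Johnson and Pe{\l}czy\'nski \cite{FJP}, one says that a pair $(X,Y)$ has the AP when the approximating operators can be chosen to leave the subspace $Y$ invariant. Both $Y$ and $X/Y$ then have the AP. Finally, $X$ has the \emph{hereditary approximation property} (HAP) when all its subspaces have the AP. We write $d_n(X)$ for the supremum of the Banach--Mazur distances from the $n$-dimensional subspaces of $X$ to $\ell_2^n$.

A space with the HAP is close to a Hilbert space. By the work of Davie, Figiel and Szankowski it has type $2-\varepsilon$ and cotype $2+\varepsilon$ for all $\varepsilon>0$; see \cite{D,Sz78}. Johnson \cite{J} found the first non-Hilbertian examples in 1980, and Pisier \cite{P} proved that weak Hilbert spaces have the HAP. In 2012 Johnson and Szankowski \cite{JS12} showed that the HAP holds whenever $d_n(X)$ grows slowly enough, their rate being slower than every iterate of the logarithm. This produced the first non-Hilbertian examples with a symmetric basis. In the other direction, Casazza, Garc\'{\i}a and Johnson \cite{CGJ} showed that Davie's construction needs only a power of $\log n$.

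In each of these classes of spaces with the HAP, the quotients have the AP too. Johnson and Szankowski asked whether this is always so.
\begin{problem}[\cite{JS12}]\label{prob:quotient}
If $X$ has the HAP, must every quotient of $X$ have the AP?
\end{problem}
A subspace of a quotient is a quotient of a subspace, so it is equivalent to ask whether the HAP passes to quotients. For reflexive spaces the question is whether it passes to duals.

A second question comes from Lidskii's formula, which equates the trace of a nuclear operator having summable eigenvalues with the sum of those eigenvalues. If the formula holds on $X$, then $X$ has the HAP \cite{JS14}, and indeed every pair $(X,Y)$ has the AP \cite{FJ15,FJ16}.
\begin{problem}[see \cite{JS14,FJ15}]\label{prob:pair}
If $X$ has the HAP, must Lidskii's formula hold on $X$? Must every pair $(X,Y)$ have the AP?
\end{problem}

Cai and Sun \cite{CS} recently settled the corresponding questions for a single subspace, which were raised in \cite{FJP}. They found a pair $(X,Y)$ without the AP in which $X$, $Y$ and $X/Y$ have the MAP. For $p>2$ they also found a copy of $\ell_p$ in $\ell_p$ whose quotient fails the AP; the case $1<p<2$ is due to Szankowski \cite{Sz09}. None of these ambient spaces has the HAP. Our first theorem shows that both conclusions can fail even when the hypothesis is imposed on every subspace.

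\begin{theorem}\label{main}
There is a uniformly convex space $X$ with a symmetric basis such that every subspace of $X$ has the MAP and some quotient of $X$ fails the AP. Moreover, $X$ carries a nuclear operator with square zero and trace one.
\end{theorem}

The space is explicit. If $(x_s^*)$ denotes the decreasing rearrangement of $(|x_i|)$, its norm is equivalent to
\begin{equation}\label{theweight}
 \Big(\sum_{t\ge0}2^t\,w_t^2\,(x^*_{2^t})^2\Big)^{1/2},\qquad
 w_t=\min_{k\ge0}\,2^k\,r_k\,2^{t/r_k},
\end{equation}
where the integers $8=r_0<r_1<\cdots$ increase sufficiently fast.

\begin{corollary}\label{dual}
The space $X$ has the HAP and contains a subspace $Y$ for which $(X,Y)$ fails the AP. Every quotient of $X^*$ has the MAP, but $X^*$ fails the HAP. In addition, $d_n(X)/\log n\to\infty$.
\end{corollary}

Thus Problems~\ref{prob:quotient} and~\ref{prob:pair} have negative answers. The method also applies to classical spaces. For $\alpha\in\R$ consider the Zygmund space
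\[
 \Lambda_\alpha=\Big\{x\in c_0:\sum_{s\ge1}(x_s^*)^2\log^{2\alpha}(s+1)<\infty\Big\}.
\]
It coincides with the Orlicz sequence space of a function equal to $t^2|\log t|^{2\alpha}$ near zero. Its unit vectors show that $d_n(\Lambda_\alpha)\ge c\log^{|\alpha|}n$, far outside the range of \cite{JS12} when $\alpha\ne0$.

\begin{theorem}\label{zygmund}
For $\alpha\in\R$ the following are equivalent:
\begin{enumerate}
\item $|\alpha|\le1$.
\item Every nilpotent nuclear operator on $\Lambda_\alpha$ has trace zero.
\item Every pair $(\Lambda_\alpha,Y)$ has the AP.
\item Every subspace of every quotient of $\Lambda_\alpha$ has the MAP.
\end{enumerate}
For $\alpha\le0$ they are also equivalent to the HAP for $\Lambda_\alpha$.
\end{theorem}
For $\alpha>1$ we obtain a quotient of $\Lambda_\alpha$ without the AP. We do not decide whether there is also such a subspace.

The negative assertions follow from a version of Davie's construction, and the new content lies in the positive ones. To prove these, we transfer a nuclear operator to a Hilbert space with an exponentially small error. There we build a positive trace-class operator $W$ that commutes with prescribed projections and dominates a multiple of its own diagonal. A spectral cutoff of $W$ spread over $r$ dyadic scales then agrees with a diagonal operator up to $O(r^{-1}\log s)$ on unit vectors with $s\ge2$ nonzero coordinates. This gives Theorem~\ref{zygmund}.

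Theorem~\ref{main} needs an argument that distinguishes subspaces from quotients. For a subspace, the vectors in a nuclear representation lie in the kernel of the operator represented. This lets us add a correction that depends linearly on those vectors and reduces the error from $O(1/r)$ to $o(1/r)$. The weight \eqref{theweight} is chosen to fit into this gain.

Section~\ref{sec:trace} introduces the spaces and the trace criteria, and contains the counterexample to the AP. Section~\ref{sec:model} develops the Hilbert space model. Theorem~\ref{zygmund} is proved in Section~\ref{sec:zygmund}. Section~\ref{sec:subspaces} constructs the correction and proves Theorem~\ref{main} and Corollary~\ref{dual}.

\section{Lorentz spaces and trace criteria}\label{sec:trace}
We give the proofs over $\R$. This suffices, because each space considered has a symmetric basis, so its complexification is real-isomorphic to the space itself. A real-linear approximant $T$ can be replaced by the complex-linear map $(T-iTi)/2$. For Theorem~\ref{zygmund}(2), apply the real statement to $U$ and $iU$. The counterexamples complexify directly.

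\subsection{The spaces \texorpdfstring{$X_w$}{Xw}}
A \emph{weight} is a monotone sequence $w=(w_t)_{t\ge0}$ of positive numbers such that
\begin{equation}\label{slow}
 w_l\le C_w\,2^{|l-t|/8}\,w_t\qquad(l,t\ge0).
\end{equation}
For $x\in c_0$, list the nonzero coordinates in order of decreasing modulus. Let $x^t$ be the restriction of $x$ to those in positions $2^t,\ldots,2^{t+1}-1$ of the list, and put $x^{[t,u)}=\sum_{t\le l<u}x^l$. Define
\[
 \|x\|_w=\Big(\sum_{t\ge0}2^tw_t^2(x^*_{2^t})^2\Big)^{1/2},\qquad
 X_w=\{x\in c_0:\|x\|_w<\infty\}.
\]
Thus $\Lambda_\alpha=X_w$ for $w_t=(1+t)^\alpha$. We use $|\cdot|$ for Hilbert space norms. For $x\in X_w$ and $f\in X_{1/w}$ set
\[
 \rho_t(x)=2^{t/2}w_t\,x^*_{2^t},\qquad \sigma_l(f)=2^{l/2}w_l^{-1}f^*_{2^l}.
\]
These sequences have $\ell_2$ norms $\|x\|_w$ and $\|f\|_{1/w}$. Counting coordinates and using \eqref{slow} gives
\begin{equation}\label{pieces}
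 |x^t|\le\frac{\rho_t(x)}{w_t},\qquad |f^l|\le w_l\sigma_l(f),\qquad
 |\langle x^t,f^l\rangle|\le C_w2^{-3|l-t|/8}\rho_t(x)\sigma_l(f).
\end{equation}

The dual of $X_w$ is $X_{1/w}$. Indeed, the rearrangement inequality gives $\sum_i|x_if_i|\le\|x\|_w\|f\|_{1/w}$. Conversely, if $x\ge0$ is decreasing and finitely supported, then $f=\sum_tw_t^2x_{2^t}\1_{[1,2^t]}$ satisfies $\langle x,f\rangle\ge\|x\|_w^2$. It also satisfies $\sigma_l(f)\le C_w\sum_{t\ge l}2^{-3(t-l)/8}\rho_t(x)$, so $\|f\|_{1/w}\le C\|x\|_w$.

For decreasing $w$, the expression $\|\cdot\|_w$ is equivalent to the norm of the Lorentz space $d(v,2)$, where $v_i=w_t^2$ for $2^t\le i<2^{t+1}$. By \eqref{slow}, $\inf_n\big(\sum_{i\le2n}v_i\big/\sum_{i\le n}v_i\big)>1$, which is Halperin's criterion for uniform convexity \cite{H}. By duality and Enflo's renorming theorem \cite{E}, every $X_w$ therefore has an equivalent uniformly convex norm. The unit vectors form a symmetric basis.

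\subsection{Nuclear operators as averages}\label{sec:averages}
Up to a positive factor, an absolutely convergent series in $X_w\widehat\otimes_\pi X_w^*$ can be written as $\E\,y\otimes f$. Here $y$ and $f$ are random vectors on a countable probability space $\Omega$, with
\[
 \|y\|_w\le1,\qquad \|f\|_{1/w}\le1\qquad\text{at every point}.
\]
We call $(y,f)$ a \emph{representation}. Its operator is $Ux=\E\langle x,f\rangle y$, and $\tr U=\E\langle y,f\rangle$. We have $U=BA$, where
\[
 A:X_w\to L_2(\Omega),\quad Ax=\langle x,f\rangle,\qquad
 B:L_2(\Omega)\to X_w,\quad B\varphi=\E\,\varphi y .
\]
The operator $M=AB$ on $L_2(\Omega)$ has kernel $\langle y(\omega'),f(\omega)\rangle$, so $\|M\|\le1$.

The following criteria are known.
\begin{lemma}\label{criteria}
Let $w$ be a weight.
\begin{enumerate}
\item If $\tr U=0$ for every representation with $UB=0$, then $X_w$ has the HAP.
\item If $\tr U=0$ whenever $U$ is nuclear and $U^3=0$, then all pairs $(X_w,Y)$ and all subspaces of quotients of $X_w$ have the AP.
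\end{enumerate}
\end{lemma}
\begin{proof}
A space $Y$ fails the AP exactly when some element of $Y\widehat\otimes_\pi Y^*$ has nonzero trace and represents the zero operator \cite[Theorem~1.e.4]{LT}. If $Y\subset X_w$, extend the functionals in such a tensor. The resulting representation has $y\in Y$ and $U|_Y=0$, so $UB=0$. This proves (1).

For $Y_2/Y_1$ with $Y_1\subset Y_2\subset X_w$, lift the vectors as well. Then $U(X_w)\subset Y_2$, $U(Y_2)\subset Y_1$ and $U|_{Y_1}=0$, so $U^3=0$. Finally, if $(X_w,Y)$ fails the AP, then \cite[Theorem~2.2]{FJ15} gives a nuclear $U$ with nonzero trace and $U(X_w)\subset Y\subset\ker U$.
\end{proof}

\subsection{A quotient without the approximation property}
The next proposition is Davie's construction \cite{D} with the norms recomputed, in the manner of \cite{CGJ,JS12}. We use the random frames of \cite[Section~3]{CS}.

\begin{proposition}\label{davie}
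Let $w$ be an increasing weight with $\sum_t1/w_t<\infty$. Then $X_{1/w}$ has a subspace without the AP, and $X_w$ has a quotient without the AP. Each of the two spaces carries a nuclear operator with square zero and trace one.
\end{proposition}
\begin{proof}
Split the coordinates into consecutive blocks $H_k=\R^{3\cdot2^k}$, $k\ge0$. Let $(F_k\ F_k')$ be independent Haar matrices in $SO(3\cdot2^k)$, with $2^k$ columns in $F_k$ and $2^{k+1}$ in $F'_k$. Define
\[
 G_k:\R^{2^{k+1}}\to H_k\oplus H_{k+1},\qquad G_kb=(F'_kb,F_{k+1}b),
\]
and let $Z\subset X_{1/w}$ be the closed span of their ranges. For a unit vector $e_i\in H_k$ put
\[
 v_i=2^{-k-1}G_kF_k'^{\top}e_i-2^{-k}G_{k-1}F_k^\top e_i\in Z,
\]
omitting the second term when $k=0$.

Let $k\ge1$ and $u=2^kv_i$. Then $|u|\le3$, and the coordinates of $u$ are entries of
\[
 -F'_{k-1}F_k^\top,\qquad \tfrac12F'_kF_k'^\top-F_kF_k^\top,\qquad \tfrac12F_{k+1}F_k'^\top .
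\]
These entries have mean zero and are Lipschitz functions of the frames, with an absolute constant. Concentration on the special orthogonal groups \cite[Chapter~6]{MS} bounds their fourth moments by $C4^{-k}$. Hence $\E\|u\|_{\ell_4}\le C2^{-k/4}$. Splitting the sum defining $\|u\|_{1/w}$ at $t=k/2$, we get
\[
 \E\|u\|_{1/w}\le C\,2^{k/8}\,\E\|u\|_{\ell_4}+\frac{C}{w_{\lfloor k/2\rfloor}}
 \le C\,2^{-k/8}+\frac{C}{w_{\lfloor k/2\rfloor}} .
\]
We may therefore fix frames with $\sum_i\|v_i\|_{1/w}<\infty$.

The operator $U=\sum_iv_i\otimes e_i^*$ has range in $Z$, and $UG_k=2^{-k-1}G_k-2^{-k-1}G_k=0$. Block $0$ contributes $1$ to its trace, and every other block contributes $1-1=0$. Restricting the functionals to $Z$ shows that $Z$ fails the AP. So does its dual $X_w/Z^\perp$. The required operators are $U$ and $U^*$.
\end{proof}

\section{A Hilbert space model}\label{sec:model}
From now on $w$ is increasing, so that $X_w\subset\ell_2$. For a random vector $z$ in a Hilbert space we write $\|z\|=(\E|z|^2)^{1/2}$.

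\subsection{Factoring the duality}
Let $r$ be a positive integer such that
\begin{equation}\label{doubling}
 w_{t+r}\le2w_t\qquad(t\ge r).
\end{equation}
Fix an integer $N\ge1$ and a number $\kappa>0$, and put $R=Nr$. Let $\HH=\ell_2\oplus H$, where $H=\ell_2(\ell_2)$. Define nonlinear maps $J:X_w\to\HH$ and $J':X_{1/w}\to\HH$ by
\begin{align*}
 Jx&=(x,J_Hx),& J_Hx&=\big(\kappa^{-1}w_{jR}\,x^{[(j-1)R,(j+2)R)}\big)_{j\ge2},\\
 J'f&=(f^{[0,2R)},J'_Hf),& J'_Hf&=\big(\kappa\,w_{jR}^{-1}\,f^{[jR,(j+1)R)}\big)_{j\ge2}.
\end{align*}

\begin{lemma}\label{factor}
With $C$ depending only on $N$ and $C_w$,
\begin{gather*}
 |J_Hx|\le\frac C\kappa\|x\|_w,\qquad
 |J'_Hf|\le C\kappa\Big(\sum_{l\ge2R}\sigma_l(f)^2\Big)^{1/2},\\
 |\langle x,f\rangle-\langle Jx,J'f\rangle|\le C\,2^{-3R/8}\|x\|_w\|f\|_{1/w}.
\end{gather*}
\end{lemma}
\begin{proof}
For $j\ge2$, condition \eqref{doubling} shows that $w$ varies by a factor at most $2^{3N}$ on $[(j-1)R,(j+2)R)$. Each $t$ lies in at most three of these intervals, so \eqref{pieces} gives the first two bounds. The difference in the last line is a sum of distinct terms $\langle x^t,f^l\rangle$ with $|l-t|>R$. Apply \eqref{pieces} and the Cauchy--Schwarz inequality for each value of $l-t$.
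\end{proof}

Given a representation $(y,f)$, let $\widetilde M$ be the operator on $L_2(\Omega)$ with kernel $\langle Jy(\omega'),J'f(\omega)\rangle$. In the Hilbert--Schmidt norm, the lemma yields
\begin{equation}\label{kernel}
 \|\widetilde M-M\|_{\HS}\le C\,2^{-3R/8}.
\end{equation}

\subsection{Two families of spectral projections}
Let $(e_i)_{i\in\mathcal I}$ be the coordinate basis of $\HH$, with $\N\subset\mathcal I$ indexing the first summand. Suppose we are given orthogonal projections $P_1,\ldots,P_n$ with sum $I$, and numbers $p_i>0$ with $\sum_ip_i\le1$. We identify sequences with diagonal operators.

\begin{lemma}\label{weight}
There is a positive operator $W$ commuting with every $P_j$ whose diagonal $d$ satisfies
\[
 \sum_id_i\le2,\qquad W\ge\frac1n\Big(p+\frac d2\Big).
\]
\end{lemma}
\begin{proof}
The maps $\mathcal P(S)=\sum_jP_jSP_j$ and $S\mapsto\operatorname{diag}S$ preserve positivity and trace. For $S\ge0$ one has the standard pinching inequality $\mathcal P(S)\ge S/n$, because $|S^{1/2}z|^2\le n\sum_j|S^{1/2}P_jz|^2$. Take
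\[
 W=\sum_{m\ge0}2^{-m}(\mathcal P\circ\operatorname{diag})^m\,\mathcal P(p).
\]
Then $\tr W\le2$ and $W=\mathcal P(p+d/2)$.
\end{proof}

For $b\ge0$, let $E_b$ and $D_b$ be the spectral projections of $W$ and of $d$ for the interval $(2^{-b},2^{1-b}]$. Both families sum to $I$, and each $E_b$ commutes with the $P_j$. Put $E_b=0$ for $b<0$, and let $b(i)$ be the index with $D_{b(i)}e_i=e_i$. The basic estimate is
\begin{equation}\label{decay}
 |E_ae_i|^2\le4n\,2^{-|a-b(i)|}.
\end{equation}
For $a\le b(i)$ it follows from $2^{-a}|E_ae_i|^2\le\langle We_i,e_i\rangle=d_i$. For $a\ge b(i)$, evaluate the inequality $W\ge(2n)^{-1}d_i\,e_i\otimes e_i$ at $E_ae_i$ to obtain
\[
 2^{1-a}|E_ae_i|^2\ge(2n)^{-1}2^{-b(i)}|E_ae_i|^4 .
\]

For a bounded real function $\Psi$ on the nonnegative integers, set
\[
 \Psi_D=\sum_b\Psi(b)D_b,\qquad \Psi_E=\sum_b\Psi(b)E_b,\qquad \Delta_\Psi=\Psi_D-\Psi_E .
\]
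Estimates with Lipschitz functions of the logarithm of an operator are familiar from Kalton's work on traces and commutators \cite{K}. We need the following one.

\begin{lemma}\label{sparse}
If $\Psi$ is $1$-Lipschitz, $t\ge1$ is an integer and $z$ has at most $2^t$ nonzero coordinates, then $|\Delta_\Psi z|\le C_n\,t\,|z|$.
\end{lemma}
\begin{proof}
Let $\bar D_j$ and $\bar E_j$ be the sums of $D_b$ and $E_b$ over $jt\le b<(j+1)t$. Replacing $\Psi(b)$ by $\Psi(t\lfloor b/t\rfloor)$ changes $\Delta_\Psi$ by at most $2t$ in norm. After this replacement,
\[
 \Delta_\Psi z=\sum_{k\ne0}\sum_j\big(\Psi(jt)-\Psi((j+k)t)\big)\bar E_{j+k}\bar D_jz .
\]
For fixed $k$ the terms are orthogonal, and their coefficients are at most $|k|t$ in modulus. The values $k=\pm1$ contribute at most $2t|z|$. For $|k|\ge2$, estimate \eqref{decay} and the Cauchy--Schwarz inequality give
\[
 |\bar E_{j+k}\bar D_jz|^2\le2^t\cdot8n\,2^{-(|k|-1)t}|\bar D_jz|^2\le8n\,2^{2-|k|}|\bar D_jz|^2 .
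\]
Summing over $k$ completes the proof.
\end{proof}

Our cutoff will always be the $1$-Lipschitz function
\[
 \Phi(b)=\min\{r,(2r-b)_+\}.
\]
Put $\Delta=\Delta_\Phi$ and $E_{<2r}=\sum_{b<2r}E_b$. Since $\tr W\le2$,
\begin{equation}\label{rank}
 \|\Delta\|\le r,\qquad \Phi_E=\Phi_EE_{<2r},\qquad \operatorname{rank}E_{<2r}\le4^r .
\end{equation}
The diagonal cutoff recovers the trace.

\begin{lemma}\label{limit}
Fix $N$, $n$ and a representation $(y,f)$. Let $r\to\infty$ through integers satisfying \eqref{doubling}. For each $r$ choose $\kappa$, the projections $P_j$ and the sequence $p$, subject to $p_i\ge2^{-i-2}$ for $i\in\N$. If $\widetilde y=(y,y_H)$ with $\|y_H\|\le C/\kappa$, then
\[
 r^{-1}\,\E\langle\Phi_D\widetilde y,J'f\rangle\longrightarrow\tr U .
\]
\end{lemma}
\begin{proof}
Lemma~\ref{factor} gives $\|J'_Hf\|=o(\kappa)$, so the coordinates in $H$ contribute $o(1)$. Fix $i\in\N$. Since $d_i\ge2^{-i-2}/n$, we have $\Phi(b(i))=r$ for large $r$. At each point of $\Omega$, the $i$th coordinate of $f^{[0,2R)}$ is eventually $f_i$. As $\E\sum_i|y_if_i|\le1$, dominated convergence applies.
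\end{proof}

\section{Nilpotent operators on the Zygmund spaces}\label{sec:zygmund}
The model of a nilpotent operator is only approximately nilpotent. The next lemma supplies projections adapted to it.

\begin{lemma}\label{flag}
Let $S$ be a contraction on a Hilbert space with $\|S^n\|\le\delta$, where $\delta>0$. There are orthogonal projections $P_1,\ldots,P_n$ with sum $I$ such that $\|P_jSP_j\|\le C_n\delta^{2^{1-n}}$ for all $j$.
\end{lemma}
\begin{proof}
The assertion is trivial if $n=1$ or $\delta\ge1$. Otherwise let $P_1$ be the spectral projection of $S^*S$ for $[0,\delta]$, and put $Q=I-P_1$. Then $\|S-SQ\|\le\sqrt\delta$, and $\sqrt\delta\,|Qz|\le|Sz|$ for all $z$. The second inequality gives $\|QS^{n-1}\|\le\sqrt\delta$. Together with the first, it gives $\|(QSQ)^{n-1}\|\le n\sqrt\delta$. Apply induction to $QSQ$ on the range of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zygmund}]
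By Lemma~\ref{criteria} and reflexivity, (2) implies (3) and (4). If $|\alpha|>1$, Proposition~\ref{davie} shows that (3) and (4) fail. It also shows that the HAP fails for $\alpha<-1$. It remains to deduce (2) from (1). The case $\alpha=0$ is classical, and taking adjoints reduces the others to $0<\alpha\le1$.

Let $w_t=(1+t)^\alpha$, so that \eqref{doubling} holds for every $r$. Let $(y,f)$ be a representation with $U^m=0$. For a large integer $q$ take
\[
 n=m+2,\qquad N=2^{n+3},\qquad r=2^q,\qquad \kappa=r^\alpha/\sqrt q .
\]
Constants in this proof do not depend on $q$. Put $\widetilde y=Jy$, $\widetilde f=J'f$ and $\widetilde U=\E\langle\,\cdot\,,\widetilde f\rangle\widetilde y$. As in Subsection~\ref{sec:averages}, $\widetilde U=\widetilde B\widetilde A$ and $\widetilde M=\widetilde A\widetilde B$. By \eqref{pieces} and Lemma~\ref{factor},
\[
 \|\widetilde A\|\,\|\widetilde B\|\le\|\widetilde f\|\,\|\widetilde y\|\le Cr .
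\]
Since $M^{m+1}=AU^mB=0$, estimate \eqref{kernel} gives
\[
 \|\widetilde U^n\|=\|\widetilde B\widetilde M^{m+1}\widetilde A\|\le Cr\,2^{-3R/8}.
\]
Lemma~\ref{flag}, applied to $\widetilde U/(Cr)$, provides projections with $\|P_j\widetilde UP_j\|\le Cr\,2^{-6r}$. Use them in Lemma~\ref{weight}, with any $p$ allowed in Lemma~\ref{limit}. The operator $\Phi_E$ commutes with each $P_j$, so \eqref{rank} yields
\begin{equation}\label{spectralpart}
 r^{-1}\big|\E\langle\Phi_E\widetilde y,\widetilde f\rangle\big|
 =r^{-1}\Big|\sum_j\tr(\Phi_EP_j\widetilde UP_j)\Big|\le Cr\,2^{-4r}.
\end{equation}

Next we estimate $\Delta\widetilde y$. Write $y=y_{(0)}+\cdots+y_{(q)}+y^{[r,\infty)}$, where $y_{(0)}=y^0$ and $y_{(j)}=y^{[2^{j-1},2^j)}$. The vector $y_{(j)}$ has at most $2^{2^j}$ nonzero coordinates. By \eqref{pieces}, $\sum_j4^{\alpha j}|y_{(j)}|^2\le C$ and $|y^{[r,\infty)}|\le r^{-\alpha}$. Lemma~\ref{sparse} and the assumption $\alpha\le1$ now give
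\begin{equation}\label{leak}
 r^{-1}|\Delta\widetilde y|\le\frac Cr\sum_{j=0}^q2^j|y_{(j)}|+r^{-\alpha}+\frac C\kappa
 \le\frac Cr\Big(\sum_{j=0}^q4^{(1-\alpha)j}\Big)^{1/2}+\frac C\kappa\le\frac C\kappa .
\end{equation}

Finally put $\beta_q=r^{-\alpha}\|f^{[0,2R)}\|$. Since $\alpha>0$,
\[
 \sum_q\beta_q^2\le\E\sum_l\sigma_l(f)^2(1+l)^{2\alpha}\sum_{q:\,N2^{q+1}>l}4^{-\alpha q}<\infty .
\]
Hence $\sqrt q\,\beta_q\to0$ along a subsequence. Along it, $\|\widetilde f\|\le\kappa\sqrt q\,\beta_q+\|J'_Hf\|=o(\kappa)$. By \eqref{spectralpart} and \eqref{leak}, $r^{-1}\E\langle\Phi_D\widetilde y,\widetilde f\rangle\to0$ along the same subsequence. Lemma~\ref{limit} shows that $\tr U=0$.
\end{proof}

\section{Subspaces beyond the logarithmic threshold}\label{sec:subspaces}
If $w_t/t\to\infty$, the error $O(1/r)$ in \eqref{leak} is too large, and Proposition~\ref{davie} shows that the conclusion for nilpotent operators can fail. We now exploit the stronger hypothesis $UB=0$ of Lemma~\ref{criteria}(1).

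\subsection{A linear correction}
An operator on $L_2(\Omega)$ acts coordinatewise on $L_2(\Omega;\HH)$, with the same norm. This action commutes with that of the operators on $\HH$. If $\VV\subset L_2(\Omega)$ is a subspace, then $\VV\otimes\HH$ denotes the space of square-integrable random vectors whose coordinates belong to $\VV$.

The essential point in the next statement is that $K$ and $\gamma$ do not depend on $r$.

\begin{proposition}\label{correction}
For all $\theta,\varepsilon\in(0,1)$ there are $K=K(\theta,\varepsilon)$ and $\gamma=\gamma(\theta,\varepsilon)>0$ with the following property. Let $y=x+h$ be a random vector in $\HH$ such that $\|h\|\le\gamma$ and, at every point,
\[
 |x|\le1,\qquad x^*_s\le s^{-1/2-\theta}\quad(s\ge1).
\]
Let $\VV$ be the closed span of the coordinates of $y$ in $L_2(\Omega)$. Let $Q$ be an orthogonal projection on $\HH$, and apply Lemma~\ref{weight} to $Q$, $I-Q$ and a sequence with $p_i\ge\frac12\E x_i^2$. Suppose that $\|E_{<2r}Qy\|\le\gamma$. Then there are random vectors $z\in\VV\otimes\HH$ and $z'$ such that
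\[
 \|Q(\Delta y-z)\|\le\varepsilon+r\|h\|,\qquad \|z\|\le K,\qquad
 \|z-z'\|\le\varepsilon,\qquad \sum_i\E|z'_i|\le K .
\]
Moreover, $z'_i=0$ whenever $x_i$ vanishes identically.
\end{proposition}

\begin{proof}
Here $C$ denotes an absolute constant, and it suffices to obtain the bounds with $C\varepsilon$ in place of $\varepsilon$. The parameters $t,\ell,t_1,L,\eta,K_1,K_2,K_3$ below depend only on $\theta$ and $\varepsilon$. The number $\gamma$ is taken small in terms of them. By Lemma~\ref{weight},
\begin{equation}\label{variance}
 \E x_i^2\le4d_i .
\end{equation}

For $u\in\HH$ and $k\in\mathbb Z$ define
\[
 \nu_k(u)=\Big(\sum_b|E_{b+k}D_bu|^2\Big)^{1/2},\qquad
 [u]=\Big(\sum_k(1+|k|)^6\nu_k(u)^2\Big)^{1/2}.
\]
If $\Psi$ is bounded and $1$-Lipschitz, orthogonality for fixed $k$ gives
\begin{equation}\label{expansion}
 \Delta_\Psi u=\sum_k\sum_b\big(\Psi(b)-\Psi(b+k)\big)E_{b+k}D_bu,\qquad
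 |\Delta_\Psi u|\le\sum_k|k|\,\nu_k(u)\le C[u].
\end{equation}
If $u$ has at most $2^t$ nonzero coordinates, \eqref{decay} gives
\begin{equation}\label{nusparse}
 \nu_k(u)\le\min\{1,C2^{(t-|k|)/2}\}\,|u|,\qquad [u]\le C(1+t)^4|u| .
\end{equation}
Since $|x^t|\le2^{-\theta t}$, it follows that $[x]$ is bounded in terms of $\theta$. Likewise $[x^{[t,\infty)}]$ and $|x^{[t,\infty)}|$ tend to zero at a rate depending only on $\theta$.

\smallskip
\emph{Step 1: a sparse correction at each point.}
Choose $t$ so that $[x^{[t,\infty)}]\le\varepsilon$, and put $x'=x^{[0,t)}$. By \eqref{nusparse} we can choose $\ell$ with $\sum_{|k|>\ell}|k|\nu_k(x')\le\varepsilon$.

Fix a point of $\Omega$. Let $S$ be the set of integers within distance $\ell$ of $\{b(i):x'_i\ne0\}$, and define
\[
 \mu(b)=\sum_{c\in S,\ c\ge b}\big(\Phi(c)-\Phi(c+1)\big),\qquad \Psi=\Phi-\mu .
\]
Then $0\le\mu\le K_1:=2^t(2\ell+1)$, and $\mu(b)=0$ for $b\ge2r$. The function $\Psi$ is $1$-Lipschitz, and it is constant within distance $\ell$ of each $b(i)$ with $x_i'\ne0$. Thus the terms with $|k|\le\ell$ vanish in the expansion \eqref{expansion} of $\Delta_\Psi x'$. We conclude that $|\Delta_\Psi x|\le C\varepsilon$.

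Choose $t_1$ so that $K_1|x^{[t_1,\infty)}|\le\varepsilon$, and set $v=\mu_Dx^{[0,t_1)}$. Since $Q$ commutes with $\mu_E$,
\[
 Q(\Delta x-v)=Q\Delta_\Psi x+Q\mu_Dx^{[t_1,\infty)}-\mu_EE_{<2r}Q(y-h).
\]
Carry out this construction at every point. If $K_1\gamma\le\varepsilon$, the random vector $v$ satisfies
\begin{equation}\label{stepone}
 \|Q(\Delta x-v)\|\le C\varepsilon,\qquad |v_i|\le K_1|x_i|,\qquad
 \#\operatorname{supp}v\le2^{t_1}.
\end{equation}
It need not belong to $\VV\otimes\HH$, because $\mu$ depends on the point.

\smallskip
\emph{Step 2: making the correction linear.}
By \eqref{nusparse} and \eqref{stepone} we can choose an integer $L$ with $[x]+[v]\le\varepsilon\sqrt L$ at every point. For $\tau\in\{0,\ldots,L-1\}$ put
\[
 j(b)=\lfloor(b+\tau)/L\rfloor,\qquad I_j=\{i:j(b(i))=j\},\qquad
 \lambda_j=\varepsilon^22^{-(j+1)L}.
\]
Each $I_j$ is finite, and
\begin{equation}\label{lambda}
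 \lambda_j\le\varepsilon^2d_i\le4^L\lambda_j\qquad(i\in I_j).
\end{equation}
Define $Y_j:\ell_2(I_j)\to L_2(\Omega)$ by $Y_je_i=y_i$, and let
\[
 \Theta_j=Y_jY_j^*(Y_jY_j^*+\lambda_j)^{-1}.
\]
This is a contraction on $L_2(\Omega)$ with range in $\VV$. On $L_2(\Omega;\HH)$ consider the two contractions
\[
 \Theta^D=\sum_b\Theta_{j(b)}D_b,\qquad \Theta^E=\sum_b\Theta_{j(b)}E_b .
\]
The second one commutes with $Q$.

First, $\Theta^D$ almost fixes $y$ in the sense we need. The operator $(I-\Theta_j)Y_j=\lambda_j(Y_jY_j^*+\lambda_j)^{-1}Y_j$ has norm at most $\sqrt{\lambda_j}$. By \eqref{lambda}, the vector $\zeta=y-\Theta^Dy$ therefore satisfies
\[
 \E\,D_b\zeta\otimes D_b\zeta\le\lambda_{j(b)}D_b\le\varepsilon^2dD_b .
\]
Together with \eqref{decay}, this gives $\E\nu_k(\zeta)^2\le\varepsilon^2\sum_id_i|E_{b(i)+k}e_i|^2\le C\varepsilon^22^{-|k|}$. Hence, by \eqref{expansion},
\begin{equation}\label{residual}
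 \|\Delta\zeta\|\le C\varepsilon .
\end{equation}

Second, we can exchange $\Theta^D$ and $\Theta^E$ for a suitable $\tau$. We have
\begin{align*}
 (\Theta^D-\Theta^E)v&=\sum_k\sum_b\big(\Theta_{j(b)}-\Theta_{j(b+k)}\big)E_{b+k}D_bv,\\
 (\Delta\Theta^D-\Theta^E\Delta)x&=\sum_k\sum_b\big(\Phi(b)-\Phi(b+k)\big)\big(\Theta_{j(b)}-\Theta_{j(b+k)}\big)E_{b+k}D_bx .
\end{align*}
For fixed $k$ the terms are orthogonal. A term vanishes unless $j(b)\ne j(b+k)$, which happens for at most $|k|$ values of $\tau$. The averages over $\tau$ of the two norms are thus at most
\[
 \frac2{\sqrt L}\sum_k|k|^{1/2}\big(\E\nu_k(v)^2\big)^{1/2}
 \quad\text{and}\quad
 \frac2{\sqrt L}\sum_k|k|^{3/2}\big(\E\nu_k(x)^2\big)^{1/2}.
\]
By the Cauchy--Schwarz inequality and the choice of $L$, we can fix $\tau$ with
\begin{equation}\label{exchange}
 \|(\Theta^D-\Theta^E)v\|+\|(\Delta\Theta^D-\Theta^E\Delta)x\|\le C\varepsilon .
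\end{equation}

Set $z=\Theta^Dv$. Then $z\in\VV\otimes\HH$ and $\|z\|\le K_1$. Moreover,
\begin{align*}
 Q(\Delta y-z)={}&Q\Delta\zeta+Q\Delta\Theta^Dh+Q(\Delta\Theta^D-\Theta^E\Delta)x\\
 &+\Theta^EQ(\Delta x-v)+Q(\Theta^E-\Theta^D)v .
\end{align*}
Now \eqref{rank}, \eqref{stepone}, \eqref{residual} and \eqref{exchange} give $\|Q(\Delta y-z)\|\le C\varepsilon+r\|h\|$.

\smallskip
\emph{Step 3: the linear correction is close to a summable one.}
For $\eta>0$ let $\xi_i=x_i\1_{\{|x_i|\ge\eta\}}$. Define $\Xi_je_i=\xi_i$ and $V_je_i=v_i$ for $i\in I_j$, and let $\Theta'_j=\Xi_j\Xi_j^*(\Xi_j\Xi_j^*+\lambda_j)^{-1}$. The resolvent identity reads
\[
 \Theta_j-\Theta'_j=\lambda_j(Y_jY_j^*+\lambda_j)^{-1}
 \big(Y_j(Y_j-\Xi_j)^*+(Y_j-\Xi_j)\Xi_j^*\big)(\Xi_j\Xi_j^*+\lambda_j)^{-1}.
\]
Since $\|(TT^*+\lambda)^{-1}T\|\le1/(2\sqrt\lambda)$ for every $T$, it gives
\[
 \|\Theta_j-\Theta'_j\|_{\HS}\le\lambda_j^{-1/2}\|Y_j-\Xi_j\|_{\HS}.
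\]
By \eqref{stepone}, \eqref{variance} and \eqref{lambda},
\[
 \E\Big(\sum_{i\in I_j}c_iv_i\Big)^2\le2^{t_1}\sum_{i\in I_j}c_i^2\,\E v_i^2\le K_2^2\lambda_j|c|^2,
 \qquad K_2^2=2^{t_1}4^{L+1}K_1^2\varepsilon^{-2}.
\]
Thus $\|V_j\|\le K_2\sqrt{\lambda_j}$. The vector $z''$ with coordinates $z''_i=\Theta'_jv_i$, $i\in I_j$, consequently satisfies
\[
 \|z-z''\|^2=\sum_j\|(\Theta_j-\Theta'_j)V_j\|_{\HS}^2\le K_2^2\|y-\xi\|^2 .
\]
We have $|x-\xi|^2\le\sum_s\min\{\eta^2,s^{-1-2\theta}\}$. Hence $\|z-z''\|\le\varepsilon$ once $\eta$ and $\gamma$ are small enough.

Finally consider $T_j=\Xi_j\Xi_j^*/\lambda_j$, that is, $T_j\varphi=\lambda_j^{-1}\sum_{i\in I_j}\xi_i\,\E(\xi_i\varphi)$. We have $\sum_i|\xi_i|\le1/\eta$ at every point, and $\E|\xi_i|\le4d_i/\eta$. By \eqref{lambda}, the norm of $T_j$ on $L_1(\Omega)$ and on $L_\infty(\Omega)$ is at most $K_3=4^{L+1}(\varepsilon\eta)^{-2}$. The same bound then holds on $L_2(\Omega)$, where $T_j\ge0$. Choose a polynomial $\pi$ within $\varepsilon/K_1$ of $s/(1+s)$ on $[0,K_3]$, and put
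\[
 z'_i=\pi(T_j)v_i\qquad(i\in I_j).
\]
Then $\|z''-z'\|\le\varepsilon$, and $z'_i=0$ when $x_i$ vanishes identically. Also
\[
 \sum_i\E|z'_i|\le C(\pi,K_3)\sum_i\E|v_i|\le C(\pi,K_3)\,2^{t_1}K_1,
\]
and this bound depends only on $\theta$ and $\varepsilon$.
\end{proof}

\subsection{Choice of the weight}
Put $r_0=8$. Given $r_{k-1}$, let $K^{(k)}$ and $\gamma^{(k)}$ be the constants of Proposition~\ref{correction} for $\theta=1/r_{k-1}$ and $\varepsilon=2^{-k}$. Choose an integer $r_k>r_{k-1}$ such that
\begin{equation}\label{growth}
 r_k\ge kK^{(k)},\qquad r_k\ge1/\gamma^{(k)},\qquad 2^{r_k/r_{k-1}}\ge2^{k+1}r_k .
\end{equation}
Define $w$ by \eqref{theweight}. Then $w_0=8$ and $w_t\le w_{t+1}\le2^{1/8}w_t$, so $w$ is an increasing weight. Moreover,
\begin{equation}\label{summable}
 \sum_t\frac1{w_t}\le\sum_k\frac1{2^kr_k(1-2^{-1/r_k})}\le\sum_k2^{1-k}<\infty .
\end{equation}
Separating the indices below $k$ from the others in the minimum gives, for $k\ge1$,
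\begin{equation}\label{profile}
 \min\{8\cdot2^{t/r_{k-1}},\,2^kr_k\}\le w_t\le2^kr_k\,2^{t/r_k}.
\end{equation}
For $t\ge r_k$, the last condition in \eqref{growth} shows that the minimum in \eqref{theweight} is attained at an index at least $k$. Therefore \eqref{doubling} holds for $r=r_k$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be $X_w$ with an equivalent uniformly convex norm. Proposition~\ref{davie} and \eqref{summable} provide the quotient and the nuclear operator. By reflexivity and Lemma~\ref{criteria}(1), it remains to show that $\tr U=0$ for every representation $(y,f)$ with $UB=0$.

For large $k$ use the model of Section~\ref{sec:model} with
\[
 r=r_k,\qquad N=16,\qquad \kappa=2^kr .
\]
Constants $C$ in this proof do not depend on $k$. Let $\VV$ be the closed span of the coordinates of $y$ in $L_2(\Omega)$, and let $\Pi$ be the orthogonal projection onto $\VV$. Put
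\[
 \widetilde y=\Pi Jy=(y,\Pi J_Hy),\qquad \widetilde f=J'f .
\]
The coordinates of $\widetilde y$ span the same space $\VV$, and $\|\Pi J_Hy\|\le C/\kappa$. For $l<2R$ we have $w_l\le2^{32}\kappa$ by \eqref{profile}, while $w_l/\kappa\to0$ for fixed $l$. So \eqref{pieces}, Lemma~\ref{factor} and dominated convergence give
\begin{equation}\label{fsmall}
 \|\widetilde f\|=o(\kappa)\qquad(k\to\infty).
\end{equation}

We first choose the projection $Q$. Since $BM=UB=0$ and $\ker B=\VV^\perp$, we have $\Pi M=0$. By \eqref{kernel}, $\|\Pi\widetilde M\Pi\|_{\HS}\le\delta:=C2^{-6r}$. The kernel of $\Pi\widetilde M\Pi$ is $\langle\widetilde y(\omega'),(\Pi\widetilde f)(\omega)\rangle$. In terms of $\Sigma=\E\,\widetilde y\otimes\widetilde y$, this says that
\[
 \E\langle\Sigma\,\Pi\widetilde f,\Pi\widetilde f\rangle\le\delta^2 .
\]
Let $Q$ be the spectral projection of $\Sigma$ for $[0,\delta]$, and let $P=I-Q$. Then $\Sigma\ge\delta P$ and $Q\Sigma Q\le\delta I$. Hence, for every Hilbert--Schmidt operator $T$ on $\HH$,
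\begin{equation}\label{twosides}
 \|P\Pi\widetilde f\|\le\sqrt\delta,\qquad \|TQ\widetilde y\|\le\sqrt\delta\,\|T\|_{\HS}.
\end{equation}

Next we verify the hypotheses of Proposition~\ref{correction} with $\theta=1/r_{k-1}$ and $\varepsilon=2^{-k}$. Let $t_0$ be the least $t$ with $8\cdot2^{\theta t}\ge\kappa$, and write
\[
 \widetilde y=x+h,\qquad x=(y^{[0,t_0)},0).
\]
By \eqref{pieces} and \eqref{profile}, $|x|\le1$, $x_s^*\le s^{-1/2-\theta}$ and $\|h\|\le C/\kappa$. Take $p_i=\frac12\E x_i^2+2^{-i-2}$ for $i\in\N$, and positive numbers of sum $1/4$ on the remaining coordinates. Apply Lemma~\ref{weight} to $Q$, $P$ and $p$. By \eqref{rank} and \eqref{twosides},
\begin{equation}\label{lowrank}
 \|E_{<2r}Q\widetilde y\|\le2^r\sqrt\delta\le C4^{-r}.
\end{equation}
For large $k$, both this quantity and $\|h\|$ are at most $1/r\le\gamma^{(k)}$. Let $z$ and $z'$ be the vectors given by the proposition, and write $K=K^{(k)}$.

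We now pair the identity
\[
 \Phi_D\widetilde y=z'+P(\Phi_D\widetilde y-z)+\big[(z-z')+Q\Phi_E\widetilde y+Q(\Delta\widetilde y-z)\big]
\]
with $\widetilde f$. The vector $z'$ is supported on $\N$, where $|\widetilde f_i|\le f_1^*\le8$. It therefore contributes at most $8K$. The vector $\Phi_D\widetilde y-z$ belongs to $\VV\otimes\HH$, so \eqref{twosides} gives
\[
 \big|\E\langle P(\Phi_D\widetilde y-z),\widetilde f\rangle\big|
 =\big|\E\langle\Phi_D\widetilde y-z,P\Pi\widetilde f\rangle\big|\le(Cr+K)\sqrt\delta .
\]
By the proposition and \eqref{lowrank}, the expression in brackets has norm at most
\[
 2\cdot2^{-k}+Cr4^{-r}+r\|h\|\le Cr/\kappa .
\]
Dividing by $r$ and using $K\le r/k$, we arrive at
\[
 r^{-1}\big|\E\langle\Phi_D\widetilde y,\widetilde f\rangle\big|
 \le\frac8k+C\sqrt\delta+\frac{C\|\widetilde f\|}\kappa .
\]
The right side tends to zero by \eqref{fsmall}. The left side tends to $|\tr U|$ by Lemma~\ref{limit}. Thus $\tr U=0$.
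\end{proof}

\begin{proof}[Proof of Corollary~\ref{dual}]
If $X/Y$ fails the AP, then so does the pair $(X,Y)$. Every quotient of $X^*$ is the dual of a subspace of $X$, and the dual of a reflexive space with the AP has the MAP \cite{G}. Proposition~\ref{davie} gives a subspace of $X^*$ without the AP.

For $2^t\le n<2^{t+1}$, every signed sum of $n$ distinct unit vectors has norm comparable to $\sqrt n\,w_t$. The parallelogram law then gives $d_n(X)\ge cw_t$. Since $1/w_t$ is decreasing and summable, $w_t/t\to\infty$.
\end{proof}

\end{document}
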